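\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algo}[theorem]{Algo}
\numberwithin{equation}{section}

\newcommand{\dR}{\mathbb{R}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}

\title[Coulomb gases at fixed temperature]{Coulomb gases at fixed temperature:\\ a spectral gap and polynomial-time sampling under constraint}
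\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Coulomb gases of $n$ particles in dimension $d\geq3$, with a temperature that is fixed at the scale of the distance between particles. We prove that the Gibbs sampler, which redraws one particle at a time, has relaxation time between $n$ and $4n/3$ on symmetric observables. This holds for all $n$ and all confining potentials whose Laplacian is bounded above, provided that the plasma coupling parameter $\Gamma$ is below a threshold depending only on $d$. No convexity is required. In dimension three the result covers $\Gamma\leq2$, and so reaches the strongly coupled regime. It follows that the structure factor and the specific heat are bounded in this range. It also follows that the gas can be sampled in total variation in polynomial time, even when it is conditioned on a large deviation of a linear statistic. The proof rests on the fact that the Mayer function of the Coulomb kernel is very nearly positive definite, and on a Hardy-type inequality which absorbs the defect.
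\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}
\label{sec:intro}

We begin with the model, then review what is known about sampling it, and end with the plan of the paper. Let $d\geq3$ and let
\[
  g(x)=\frac{1}{(d-2)|x|^{d-2}},\qquad -\Delta g=c_d\delta_0,
\]
be the Coulomb kernel, where $c_d$ is the area of the unit sphere of $\dR^d$. Given a confining potential $V$ and $\beta_n>0$, the \emph{Coulomb gas} is the random vector $X_n=(X_{n,1},\ldots,X_{n,n})$ of $(\dR^d)^n$ with law
\begin{equation}\label{eq:Pn}
  P_n(\mathrm{d}x)=\frac{\e^{-\beta_nH_n(x)}}{Z_n}\dd x,
  \qquad
  H_n(x)=\frac1n\sum_{i=1}^nV(x_i)+\frac1{n^2}\sum_{i\neq j}g(x_i-x_j).
\end{equation}
When $\beta_n/n\to\infty$ and $V$ grows fast enough, the empirical measure $\mu_n=\frac1n\sum_i\delta_{X_{n,i}}$ converges to the \emph{equilibrium measure}, which is the minimizer over probability measures of
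\[
  \cE(\nu)=\int V\dd\nu+\iint g(x-y)\,\nu(\mathrm{d}x)\nu(\mathrm{d}y).
\]
For regular $V$, its density is $\Delta V/(2c_d)$ on its support.

Two scalings of $\beta_n$ must be distinguished. In the \emph{mean-field} regime, $\beta_n$ is of order $n$ and neighbouring particles hardly feel each other. In the \emph{fixed temperature} regime,
\begin{equation}\label{eq:fixed}
  \beta_n=\beta n^{1+2/d}\quad\text{with $\beta>0$ fixed},
\end{equation}
the interaction between neighbours is comparable to the temperature. The gas is then the one-component plasma of statistical physics. If $\Delta V\leq\Lambda$, the strength of the interaction is measured by the \emph{coupling parameter}
\begin{equation}\label{eq:Gamma}
  \Gamma=\frac{2\beta_n}{n^{1+2/d}}\Big(\frac{\Lambda}{2d}\Big)^{1-2/d}.
\end{equation}
For $V=|\cdot|^2$ we have $\Gamma=2\beta$. For $d=3$, $\Gamma$ is the usual ratio between the temperature-scaled energy of two charges at the Wigner--Seitz distance and unity, computed at the largest allowed density. A plasma is called strongly coupled when $\Gamma\geq1$, see \cite{BH}, and numerical studies place its crystallization near $\Gamma=175$, see \cite{PC}.

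Coulomb gases have been simulated by Markov chains since the work of Brush, Sahlin and Teller \cite{BST}. Chafaï and Ferré \cite{CF} proposed a Hybrid Monte Carlo method. Chafaï, Ferré and Stoltz \cite{CFS} then considered the gas conditioned on a rare event such as
\begin{equation}\label{eq:event}
  S=\varphi(X_{n,1})+\cdots+\varphi(X_{n,n})\leq0.
\end{equation}
They showed that the conditioned empirical measure converges to the equilibrium measure of a modified potential $V+\alpha\varphi$, and they designed a constrained algorithm to explore the conditioned law at finite $n$. These algorithms come without a bound on their running time. The question behind them is whether a Coulomb gas, conditioned or not, can be sampled in a time polynomial in $n$.

For fixed $n$, exponential ergodicity of Langevin dynamics is proved in \cite{BCF,LM}. Estimates that are uniform in $n$ have recently been obtained in the mean-field regime, by Becker and Menegaki \cite{BM}, Rosenzweig \cite{Ros}, and Guillin, Liu, Nectoux and Wu \cite{GLNW}. At fixed temperature, the known results are planar. Chafaï \cite{Cha} and Suzuki found the optimal Poincaré inequality for the Ginibre ensemble (see the account in \cite{Ros}), and Boursier and Leblé \cite{BL} study the fluid phase of the planar plasma. Rapid mixing for discretized planar gases, up to the Ginibre coupling, is contained in the work of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} on powers of determinants.

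In dimension $d\geq3$ at fixed temperature, local laws are available \cite{AS}, while finer results on fluctuations assume the absence of a phase transition \cite{Ser}. Debye screening is known for regularized models at sufficiently weak coupling, by cluster expansions \cite{BF,Imb}. The usual criteria for rapid mixing of continuum gases \cite{BCDP,MP} ask for a short-range interaction and a small activity. They do not apply here, because the attraction of the confinement is compensated only by the repulsion of the other particles. To our knowledge, no polynomial mixing bound was known in this regime, for any $\beta>0$.

Our aim is to prove such a bound, with the optimal relaxation time and in an explicit range of couplings. Section~\ref{sec:gap} contains the main result, Theorem~\ref{th:gap}: a spectral gap for the Gibbs sampler which is uniform in $n$ and in $V$, and which holds for $\Gamma\leq2$ when $d=3$. We also draw two consequences for the equilibrium state. In Section~\ref{sec:sampling} we deduce polynomial-time sampling, first of $P_n$ and then of $P_n$ conditioned on \eqref{eq:event}. The proofs are gathered in the appendices.

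\subsection*{Notation}

A function on $(\dR^d)^n$ is \emph{symmetric} if it is invariant under permutations of the particles. The symbols $\dE$, $\Var$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the Gibbs measure under consideration and to its $L^2$ space. We write $\rho_i$ for the conditional density of $x_i$ given $(x_j)_{j\neq i}$, and $\sE_i$ and $\Var_i$ for the corresponding conditional expectation and variance. Thus $\sE_i$ and $\sQ_i=\mathrm{Id}-\sE_i$ are orthogonal projections. We set
\[
  \sL=\sum_{i=1}^n\sQ_i,\qquad \sG=\frac1n\sum_{i=1}^n\sE_i=\mathrm{Id}-\frac{\sL}{n},
  \qquad\theta_n=\frac{\beta_n}{n}.
\]
The operator $\sG$ is the Markov operator of the \emph{Gibbs sampler}, which picks a particle at random and redraws it from its conditional law. The ball of radius $r$ centered at $0$ is $B_r$, and $g(s)$ stands for the value of $g$ on the sphere of radius $s$. The constants $c,C>0$ may change from line to line and do not depend on $n$ or on the accuracy $\varepsilon$.

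\section{From bounded Laplacian to spectral gap}
\label{sec:gap}

Our main result is an Efron--Stein inequality for the Coulomb gas. Its proof is given in Appendices~\ref{sec:proofgap} and~\ref{sec:prooffourier}.

\begin{theorem}[Uniform spectral gap]\label{th:gap}
For every $d\geq3$ there is $\Gamma_d>0$, with
\[
  \Gamma_3=2,
\]
such that the following holds. Let $n\geq2$ and $\beta_n,\Lambda>0$. Let $V:\dR^d\to(-\infty,+\infty]$ be such that $V-\Lambda|\cdot|^2/(2d)$ is superharmonic and $\e^{-\theta_nV}$ is integrable. If the coupling parameter \eqref{eq:Gamma} satisfies $\Gamma\leq\Gamma_d$, then every symmetric $F\in L^2(P_n)$ satisfies
\begin{equation}\label{eq:gap}
  \Var(F)\leq\frac43\sum_{i=1}^n\dE\big[\Var_i(F)\big].
\end{equation}
Equivalently, the spectral gap of $\sG$ on symmetric functions is at least $3/(4n)$.
\end{theorem}

For $V$ of class $\mathcal{C}^2$, the superharmonicity assumption reads $\Delta V\leq\Lambda$. For $d=3$ and $V=|\cdot|^2$, the theorem covers all $\beta_n\leq n^{5/3}$.

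\begin{remark}[Optimality]
The constant $4/3$ cannot be replaced by a number smaller than $1$. Indeed, let $F$ count the particles in a small ball, and let $t=\dE F$. Then $\Var(F)\geq t-t^2$, while the sum in \eqref{eq:gap} is at most $t$. The relaxation time of the Gibbs sampler therefore lies between $n$ and $4n/3$. We do not claim that $\Gamma_3=2$ is the best threshold.
\end{remark}

\begin{remark}[Admissible potentials]
Only an upper bound on $\Delta V$ is used. The potential may have any number of wells, of any depth. The equilibrium measure may have holes or several components, and the observable $F$ may involve the edge. Fixed positive charges may be added to $V$, since their potential is superharmonic. Hard walls are not allowed.
\end{remark}

\begin{remark}[Strategy and earlier ideas]
We prove that $\sL^2\geq\frac34\sL$, which reduces the problem to an estimate on two particles. Squaring the generator is classical, see \cite{BCDP,Cap}, and is closely related to the trickling down theorem \cite{Opp,ALOV}. Kondratiev, Kuna and Ohlerich \cite{KKO} observed that it gives a gap at every activity when the Mayer function is positive definite. For the hard-core model, a lower bound on the spectrum of the interaction plays the same role in \cite{CCCYZ,GJMPPS}.

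The Coulomb Mayer function $1-\e^{-g}$ is not positive definite. However, we show that for $d=3$ its Fourier transform is larger than $-8\cdot10^{-4}$, and this is why strong coupling can be reached. The remaining error is multiplied by a conditional density which has no useful uniform bound, since a configuration may contain large holes. We absorb this error into the second order term of $\sL^2$, by a Hardy-type inequality whose weights depend on the rank of a neighbour. This step relies on averaging over spheres, an idea developed by Thoma \cite{Tho} to bound correlation functions.
\end{remark}

From now on we work in the following setting.

\begin{assumption}[Fixed temperature]\label{as:V}\
\begin{itemize}
\item $V$ is $\mathcal{C}^2$, and $V(x)\geq a|x|^q-R$ for some $a,R>0$ and $q>1$;
\item $\Delta V\leq\Lambda$ on $\dR^d$;
\item $\beta_n$ is given by \eqref{eq:fixed}, and $\Gamma\leq\Gamma_d$.
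\end{itemize}
\end{assumption}

\begin{corollary}[Structure factor and specific heat]\label{co:static}
Under Assumption~\ref{as:V}, every bounded measurable $f:\dR^d\to\mathbb{C}$ satisfies
\begin{equation}\label{eq:structure}
  \Var\Big(\sum_{i=1}^nf(X_{n,i})\Big)\leq\frac{4n}{3}\Var\big(f(X_{n,1})\big).
\end{equation}
Moreover $\Var(\beta_nH_n)\leq Cn$ for $n$ large enough.
\end{corollary}

Taking $f(x)=\e^{\mathrm{i}\xi\cdot x}$ shows that the connected structure factor is at most $4/3$ at every wave vector, so that it has no Bragg peak. The second bound says that the specific heat per particle stays bounded. In dimension three, both statements hold for all $\Gamma\leq2$. The proof is in Appendix~\ref{sec:proofcor}.

\section{Sampling in polynomial time}
\label{sec:sampling}

We first treat the unconditioned gas in Section~\ref{sec:uncond}, and then turn to conditioning in Section~\ref{sec:cond}.

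\subsection{The unconditioned gas}
\label{sec:uncond}

The Gibbs sampler requires exact draws from $\rho_i$. The following Metropolis version does not, and each of its steps costs $O(n)$ evaluations of $g$ and $V$. Let $m$ be the probability density on $\dR^d$ proportional to $\e^{-|x|}$.

\begin{algo}[Replacement Metropolis]\label{algo:metro}
Let $\ell=\lceil n^{1/d}\rceil$. Fix $n$ distinct cubes of the form $u/\ell+[0,1/(2\ell)]^d$ with $u\in\{0,\ldots,\ell-1\}^d$. Draw one uniform point in each cube, and label these points in a uniformly random order. Then repeat the following step:
\begin{enumerate}
\item pick $i$ uniformly in $\{1,\ldots,n\}$ and draw $y$ with density $m$;
\item let $x'$ be the current configuration $x$ with $x_i$ replaced by $y$;
\item move to $x'$ with probability $\min\big(1,\e^{-\beta_n(H_n(x')-H_n(x))}m(x_i)/m(y)\big)$.
\end{enumerate}
\end{algo}

\begin{corollary}[From spectral gap to mixing time]\label{co:mixing}
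Under Assumption~\ref{as:V}, let $n$ be large enough and $\varepsilon\in(0,1/2]$. The law of the configuration after $T$ steps of Algorithm~\ref{algo:metro} is within $\varepsilon$ of $P_n$ in total variation as soon as
\[
  T\geq Cn^2\big(n^{1+2/d}+\log(1/\varepsilon)\big).
\]
For the Gibbs sampler with the same initial law, the factor $n^2$ can be replaced by $n$.
\end{corollary}

The proof is in Appendix~\ref{sec:proofcor}.

\subsection{Conditioning on a linear statistic}
\label{sec:cond}

Let $S(x)=\sum_i\varphi(x_i)$. For $\alpha\geq0$, let $P_n^\alpha$ be the law \eqref{eq:Pn} with $V$ replaced by $V_\alpha=V+\alpha\varphi$. Thus $P_n^\alpha$ has density proportional to $\e^{-\theta_n\alpha S}$ with respect to $P_n$. Let $\nu_\alpha$ be the equilibrium measure of $V_\alpha$, and let $\mu^\varphi$ be the minimizer of $\cE$ under the constraint $\nu(\varphi)\leq0$. By \cite[Theorem~3.7 and Corollary~3.8]{CFS}, $\mu^\varphi$ is unique and is the limit of the conditioned empirical measure.

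\begin{assumption}\label{as:phi}
The function $\varphi$ is $\mathcal{C}^2$ and Lipschitz, and there is $\alpha_0>0$ such that:
\begin{itemize}
\item $V$ and $V_{\alpha_0}$ satisfy Assumption~\ref{as:V}, with the same $\Lambda$ and $\beta$;
\item $\nu_0(\varphi)>0>\nu_{\alpha_0}(\varphi)$;
\item $\nabla\varphi$ does not vanish identically on the support of $\mu^\varphi$.
\end{itemize}
\end{assumption}

The first condition passes to all $V_\alpha$ with $0\leq\alpha\leq\alpha_0$. The inequality $\nu_0(\varphi)>0$ means that the event $\{S\leq0\}$ is rare, with probability at most $\e^{-cn^{1+2/d}}$. The inequality $\nu_{\alpha_0}(\varphi)<0$ holds for large $\alpha_0$ whenever $\varphi$ takes a negative value. In particular, all rare constraints on the barycenter, given by $\varphi(x)=b-x\cdot v$ with $v\neq0$, are covered under Assumption~\ref{as:V} alone, since then $\Delta\varphi=0$.

\begin{algo}[Tilt and reject]\label{algo:reject}
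Given $\alpha\geq0$ and integers $T_0,T_1$, run Algorithm~\ref{algo:metro} with the potential $V_\alpha$ for $T_0$ steps. Then:
\begin{enumerate}
\item stop and return the current configuration $x$ with probability
\[
  r(x)=\e^{\theta_n\alpha S(x)}\ind_{S(x)\leq0};
\]
\item otherwise run $T_1$ further steps from $x$, and go back to (1).
\end{enumerate}
\end{algo}

\begin{theorem}[Sampling under constraint]\label{th:cond}
Suppose that Assumption~\ref{as:phi} holds. Let $n$ be large enough and $\varepsilon\in(0,1/2]$. Then the set
\[
  \mathcal{A}_n=\big\{\alpha\in[0,\alpha_0]:\tfrac14\leq P_n^\alpha(S\leq0)\leq\tfrac34\big\}
\]
is not empty, and the following properties hold.
\begin{enumerate}
\item For every $\alpha\in\mathcal{A}_n$, the Chernoff bound is sharp up to a polynomial factor:
\begin{equation}\label{eq:chernoff}
  \frac{c}{n^{1+2/d}}\leq\frac{P_n(S\leq0)}{\int\e^{-\theta_n\alpha S}\dd P_n}\leq1.
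\end{equation}
\item Let $\alpha\in\mathcal{A}_n$, $T_0=\lceil Cn^2(n^{1+2/d}+\log(1/\varepsilon))\rceil$ and $T_1=\lceil Cn^2\log(n/\varepsilon)\rceil$, with $C$ large enough. The output of Algorithm~\ref{algo:reject} is within $\varepsilon$ of $\mathrm{Law}(X_n\mid S\leq0)$ in total variation. The expected number of Metropolis steps is
\[
  O\big(n^{3+2/d}\log(n/\varepsilon)\big).
\]
\item An element of $\mathcal{A}_n$ can be found, with probability at least $1-\varepsilon$, by $O(\log n\,\log(n/\varepsilon))$ runs of Algorithm~\ref{algo:metro} of length $O(n^{3+2/d})$.
\end{enumerate}
\end{theorem}

Our bound for the conditioned gas thus exceeds the one for the unconditioned gas only by logarithmic factors. The parameter $\alpha$ plays at finite $n$ the role of the Lagrange multiplier of \cite{CFS}. The proof is given in Appendix~\ref{sec:proofcond}.

\begin{remark}[What is not covered]
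We prove nothing about Langevin or Hybrid Monte Carlo dynamics used alone. In a potential with several wells they must cross barriers of order $\theta_n$, so that polynomial mixing cannot be expected for them in our generality. Their steps can be inserted between ours without affecting the bounds, provided that they preserve the Gibbs measure and commute with relabelling. We do not treat equality constraints or the quadratic constraints of \cite{CFS}. Finally, the relaxation time in Theorem~\ref{th:gap} has the optimal order, but we have not tried to optimize the exponents in this section.
\end{remark}

\appendix

\section{Proof of Theorem~\ref{th:gap}}
\label{sec:proofgap}

The measure $P_n$ has density proportional to
\begin{equation}\label{eq:mu}
  \exp\Big(-\tau\sum_{i<j}g(x_i-x_j)-\sum_iU(x_i)\Big),
  \quad\text{with $U-\frac\kappa2|\cdot|^2$ superharmonic},
\end{equation}
where $\tau=2\beta_n/n^2$ and $\kappa=\theta_n\Lambda/d$. In these variables $\Gamma=\tau^{2/d}\kappa^{1-2/d}$. The change of variables $x=\lambda y$ turns $(\tau,\kappa)$ into $(\tau\lambda^{2-d},\kappa\lambda^2)$, and affects neither $\Gamma$ nor \eqref{eq:gap}. Moreover $\kappa$ can always be increased. It is therefore enough to treat one pair $(\tau,\kappa)$ in each dimension. We take
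\begin{equation}\label{eq:normal}
  (\tau,\kappa)=(2,2)\ \text{ if }d=3,\qquad(\tau,\kappa)=(\tau_d,1)\ \text{ if }d\geq4,
\end{equation}
where $\tau_d\in(0,1]$ is chosen in Lemma~\ref{le:rank}. We let $\Gamma_d$ be the corresponding value of $\Gamma$.

Fix $i\neq j$, freeze the other particles, and set
\[
  k=\e^{-\tau g},\qquad
  w(y)=\exp\Big(-U(y)-\tau\sum_{l\neq i,j}g(y-x_l)\Big),\qquad
  N(x)=\int k(y-x)w(y)\dd y.
\]
The function $w$ is integrable and almost everywhere positive. The conditional law of $(x_i,x_j)$ has density proportional to $w(x_i)w(x_j)k(x_i-x_j)$, and $\rho_j=k(\cdot-x_i)w/N(x_i)$.

The average of $U$ over the sphere $\partial B(x,s)$ is at most $U(x)+\kappa s^2/2$. By Newton's theorem, the average of $g(\cdot-x_l)$ over this sphere is $\min(g(x-x_l),g(s))$. Jensen's inequality then gives, whenever $w(x)>0$,
\begin{equation}\label{eq:mean}
  \frac{1}{c_ds^{d-1}}\int_{\partial B(x,s)}w\ \geq\ w(x)\exp\Big(-\frac{\kappa s^2}{2}+\tau\sum_{l\neq i,j}\big(g(x-x_l)-g(s)\big)_+\Big).
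\end{equation}
Integrating over $s\leq\kappa^{-1/2}$, we see in particular that
\begin{equation}\label{eq:sup}
  \sup w\leq\frac{\e^{1/2}\kappa^{d/2}}{|B_1|}\int w.
\end{equation}
These two inequalities hold for all $(\tau,\kappa)$ and for any number of frozen particles.

The first ingredient concerns the Mayer function. It is proved in Appendix~\ref{sec:prooffourier}.

\begin{lemma}[Almost positivity]\label{le:fourier}
There is a constant $A_d>0$, with $A_3=8\cdot10^{-4}$, such that for all $\tau>0$ and all real $h\in L^1(\dR^d)\cap L^2(\dR^d)$,
\[
  \iint\big(1-\e^{-\tau g(x-y)}\big)h(x)h(y)\dd x\dd y\geq-A_d\,\tau^{\frac{d}{d-2}}\int h^2.
\]
\end{lemma}

The defect in this inequality will enter through the quantity
\[
  D_{ij}=D(x_i),\qquad\text{where}\quad D(x)=A_d\,\tau^{\frac d{d-2}}\,\frac{w(x)}{N(x)}.
\]
It does not depend on $x_j$. We bound it in terms of the rank of $x_j$ among the neighbours of $x_i$. For integers $M\geq1$, put
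\[
  \omega_M=\frac1{M(M+1)}\ \text{ if }d=3,\qquad
  \omega_M=\frac{\tau}{(1+\tau M)^2}\ \text{ if }d\geq4.
\]
In both cases $\omega_M\leq1/2$ and $\sum_M\omega_M\leq1$. Define
\[
  \omega_{ij}=\omega_{M_{ij}},\qquad M_{ij}=1+\#\{l\neq i,j:|x_l-x_i|<|x_j-x_i|\}.
\]
For fixed $i$, the ranks $M_{ij}$ are almost surely distinct. Hence
\begin{equation}\label{eq:sumomega}
  \sum_{j\neq i}\omega_{ij}\leq1.
\end{equation}

\begin{lemma}[Rank weights]\label{le:rank}
If $d=3$, or if $d\geq4$ and $\tau_d$ is small enough, then
\[
  D_{ij}\leq\frac15\,\sE_j\omega_{ij}\leq\frac1{10}.
\]
\end{lemma}

\begin{proof}
Write $x=x_i$. We may assume that $w(x)>0$, so that the distances $s_l=|x_l-x|$, $l\neq i,j$, are positive. For $s>0$, set
\[
  M(s)=1+\#\{l:s_l<s\},\qquad
  h(s)=-\tau g(s)-\frac{\kappa s^2}{2}+\tau\sum_l\big(g(s_l)-g(s)\big)_+.
\]
Polar coordinates and \eqref{eq:mean} give
\begin{equation}\label{eq:J}
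  \sE_j\omega_{ij}\geq\frac{w(x)}{N(x)}\,J,\qquad J=c_d\int_0^\infty s^{d-1}\omega_{M(s)}\e^{h(s)}\dd s.
\end{equation}
We need a lower bound on $J$ which does not depend on the $s_l$. The function $h$ is locally Lipschitz, tends to $-\infty$ at infinity, and satisfies
\[
  h'(s)=\big(\tau M(s)-\kappa s^d\big)s^{1-d}\ \text{ a.e.},\qquad h(1)\geq-\frac{\tau}{d-2}-\frac\kappa2.
\]
Integrating the derivative of $s^{-d-2}\e^{h(s)}$ over $[1,\infty)$, we obtain
\[
  \e^{h(1)}=\int_1^\infty\big(\kappa s^d+(d+2)s^{d-2}-\tau M(s)\big)s^{-2d-1}\e^{h(s)}\dd s.
\]
Suppose that a constant $C_*$ satisfies
\begin{equation}\label{eq:bellman}
  (\kappa+d+2)t-\tau M\leq C_*\,\omega_M\,t^3\qquad\text{for all }t\geq1\text{ and }M\geq1.
\end{equation}
Taking $t=s^d$ and using $s^{d-2}\leq t$, we find $\e^{h(1)}\leq C_*J/c_d$. Therefore
\begin{equation}\label{eq:Jlow}
  J\geq\frac{c_d}{C_*}\exp\Big(-\frac{\tau}{d-2}-\frac\kappa2\Big).
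\end{equation}
It is enough to check \eqref{eq:bellman} when its left-hand side is positive.

If $d=3$, the inequality of arithmetic and geometric means gives
\[
  M(M+1)(7t-2M)\leq\Big(M+\frac12\Big)^2(7t-2M)\leq\Big(\frac{7t+1}{3}\Big)^3\leq19\,t^3.
\]
So $C_*=19$ is admissible, and $J\geq4\pi\e^{-3}/19>0.0329$. Since $A_3\tau^3=0.0064<J/5$, the claim follows from \eqref{eq:J}.

If $d\geq4$, we have $\tau M\leq(d+3)t$, so that $1/\omega_M\leq(d+4)^2t^2/\tau$. Thus $C_*=(d+4)^3/\tau$ is admissible, and $J\geq c_d\e^{-1}(d+4)^{-3}\tau$ for $\tau\leq1$. As $d/(d-2)>1$, we have $A_d\tau^{d/(d-2)}\leq J/5$ for $\tau$ small enough.
\end{proof}

\begin{lemma}[Two particles]\label{le:two}
For every bounded symmetric $F$ and all $i\neq j$,
\[
  \langle\sQ_iF,\sQ_jF\rangle\geq\|\sQ_j\sQ_iF\|^2-\dE\Big[\frac{D_{ij}}{1-D_{ij}}\,(\sE_j\sQ_iF)^2\Big].
\]
\end{lemma}

\begin{proof}
We prove the inequality conditionally on the other particles, and all expectations in this proof are conditional. Write $(x,y)=(x_i,x_j)$ and $\mathcal{Z}=\int wN$. Both $x$ and $y$ have law $\pi=wN/\mathcal{Z}$. Let $\mathsf{T}$ be the Markov operator
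\[
  \mathsf{T}f(x)=\frac1{N(x)}\int k(y-x)w(y)f(y)\dd y.
\]
Since $F$ is symmetric, there is a bounded function $f$ such that $\sE_jF=f(x)$ and $\sE_iF=f(y)$. Consequently,
\[
  \sQ_iF-\sQ_jF=f(x)-f(y),\qquad \sE_j\sQ_iF=v(x)\quad\text{with}\quad v=f-\mathsf{T}f.
\]
Moreover $\|\sQ_iF\|=\|\sQ_jF\|$ by symmetry. Hence
\begin{equation}\label{eq:identity}
\begin{aligned}
  \langle\sQ_iF,\sQ_jF\rangle
  &=\|\sQ_iF\|^2-\frac12\,\dE\big[(f(x)-f(y))^2\big]\\
  &=\|\sQ_j\sQ_iF\|^2+\int v^2\dd\pi-\int fv\dd\pi.
\end{aligned}
\end{equation}
Adding a constant to $f$ changes neither $v$ nor $\int fv\dd\pi$. We may thus assume that $\int fw=0$. By \eqref{eq:sup}, $fw\in L^1\cap L^2$, and Lemma~\ref{le:fourier} gives
\[
  \int fv\dd\pi=\int f^2\dd\pi+\frac1{\mathcal{Z}}\iint\big(1-k(x-y)\big)(fw)(x)(fw)(y)\dd x\dd y
  \geq\int(1-D)f^2\dd\pi.
\]
Since $D\leq1/10$ by Lemma~\ref{le:rank}, the Cauchy--Schwarz inequality yields
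\[
  \Big(\int fv\dd\pi\Big)^2\leq\int(1-D)f^2\dd\pi\int\frac{v^2}{1-D}\dd\pi
  \leq\int fv\dd\pi\int\frac{v^2}{1-D}\dd\pi.
\]
Thus $\int fv\dd\pi\leq\int v^2/(1-D)\dd\pi$. We insert this bound in \eqref{eq:identity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
We first prove a Hardy-type inequality. For real $u,b$ and $t\geq0$ we have $u^2+t(b+u)^2\geq tb^2/(1+t)$. Let $G$ be a bounded function, and take $u=\sQ_jG$, $b=\sE_jG$ and $t=\omega_{ij}/4\leq1/8$. This gives
\[
  (\sQ_jG)^2+\frac14\,\omega_{ij}G^2\geq\frac29\,\omega_{ij}(\sE_jG)^2.
\]
The function $\sE_jG$ does not depend on $x_j$. By Lemma~\ref{le:rank},
\[
  \frac29\,\sE_j\omega_{ij}\geq\frac{10}{9}D_{ij}\geq\frac{D_{ij}}{1-D_{ij}}.
\]
Taking expectations, we obtain
\begin{equation}\label{eq:hardy}
  \dE\Big[\frac{D_{ij}}{1-D_{ij}}(\sE_jG)^2\Big]\leq\|\sQ_jG\|^2+\frac14\,\dE[\omega_{ij}G^2].
\end{equation}

Now let $F$ be bounded and symmetric. Lemma~\ref{le:two} and \eqref{eq:hardy} with $G=\sQ_iF$ give
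\[
  \langle\sQ_iF,\sQ_jF\rangle\geq-\frac14\,\dE\big[\omega_{ij}(\sQ_iF)^2\big].
\]
We sum over $i\neq j$ and use \eqref{eq:sumomega}:
\[
  \|\sL F\|^2=\sum_i\|\sQ_iF\|^2+\sum_{i\neq j}\langle\sQ_iF,\sQ_jF\rangle
  \geq\frac34\sum_i\|\sQ_iF\|^2=\frac34\langle F,\sL F\rangle.
\]
The operator $\sL$ is bounded, self-adjoint and non-negative, and it preserves the symmetric subspace of $L^2(P_n)$. By density, $\sL^2\geq\frac34\sL$ on this subspace, where the spectrum of $\sL$ is therefore contained in $\{0\}\cup[3/4,\infty)$. If $\sL F=0$, then for each $i$ the function $F$ is almost everywhere independent of $x_i$. Since $P_n$ is equivalent to the Lebesgue measure, $F$ is constant. Hence $\langle F,\sL F\rangle\geq\frac34\Var(F)$, which is \eqref{eq:gap}.
\end{proof}

\section{Proof of Lemma~\ref{le:fourier}}
\label{sec:prooffourier}

By scaling we may take $\tau=1$. We first treat all dimensions, and then compute the constant for $d=3$.

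\subsection*{Step 1: the Mayer function is a Coulomb potential}
The function $\Phi=1-\e^{-g}$ is smooth on $\dR^d$ and vanishes at infinity. It satisfies
\[
  -\Delta\Phi=\sigma,\qquad\sigma=\e^{-g}|\nabla g|^2\geq0,\qquad\int\sigma=c_d.
\]
By Liouville's theorem, $\Phi=c_d^{-1}g*\sigma$. The Fourier transform $\widehat\sigma$ is real, bounded, continuous, and positive near $0$. Hence
\[
  A=\sup_{\xi\neq0}\frac{\max(-\widehat\sigma(\xi),0)}{|\xi|^2}<\infty.
\]
For $\delta>0$, the function $\Phi_\delta=(\delta-\Delta)^{-1}\sigma$ is integrable, and its Fourier transform $\widehat\sigma/(\delta+|\xi|^2)$ is at least $-A$. By Plancherel's theorem,
\[
  \iint\Phi_\delta(x-y)h(x)h(y)\dd x\dd y\geq-A\int h^2.
\]
As $\delta\downarrow0$ we have $0\leq\Phi_\delta\uparrow\Phi\leq1$, and dominated convergence gives the lemma for any $A_d\geq A$. It remains to show that $A\leq8\cdot10^{-4}$ when $d=3$.

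\subsection*{Step 2: low frequencies}
Let $d=3$, and write $k=|\xi|$ and $x=2\sqrt k$. Here $\sigma(y)=\e^{-1/|y|}|y|^{-4}$, so that
\begin{equation}\label{eq:sigmahat}
  \widehat\sigma(\xi)=4\pi\int_0^\infty\frac{\sin(kr)}{kr}\,\frac{\e^{-1/r}}{r^2}\dd r.
\end{equation}
The probability measure $\e^{-1/r}r^{-2}\dd r$ gives mass $\e^{-1/2}>0.6$ to $(0,2]$. If $x\leq5/3$ then $k<0.7$, and $\sin(kr)/(kr)>0.7$ on that interval. This ratio is always at least $-1/\pi$. Since $0.6\times0.7>0.4/\pi$, we conclude that $\widehat\sigma(\xi)>0$ for $x\leq5/3$.

\subsection*{Step 3: modulus and phase}
We use two classical formulas for the modified Bessel function $K_2$, see \cite[\S6.22 and \S7.3]{Wat}:
\[
  \int_0^\infty\e^{-1/r-pr}\frac{\mathrm{d}r}{r^3}=2pK_2(2\sqrt p),\qquad
  K_2(z)=\sqrt{\frac{\pi}{2z}}\,\e^{-z}\,\dE\Big[\Big(1+\frac{T}{2z}\Big)^{3/2}\Big].
\]
The first holds for $\operatorname{Re}p>0$, and by continuity for $p=\mathrm{i}k$. In the second, $\operatorname{Re}z>0$ and $T$ has the gamma law of shape $5/2$, so that $\dE T=5/2$ and $\dE T^2=35/4$. The first formula and \eqref{eq:sigmahat} give $\widehat\sigma(\xi)=-8\pi\operatorname{Re}K_2(x\e^{\mathrm{i}\pi/4})$. With $\zeta=\e^{-\mathrm{i}\pi/4}$ and $I=\dE[(1+\zeta T/(2x))^{3/2}]$, the second then gives
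\begin{equation}\label{eq:phase}
  -\frac{\widehat\sigma(\xi)}{|\xi|^2}=128\pi\sqrt{\frac\pi2}\;x^{-9/2}\e^{-x/\sqrt2}\,|I|\cos\Theta,
  \qquad\Theta=\frac x{\sqrt2}+\frac\pi8-\arg I.
\end{equation}
For $u\geq0$, the second derivative of $u\mapsto(1+\zeta u)^{3/2}$ is $-\frac{3\mathrm{i}}{4}(1+\zeta u)^{-1/2}$. It has modulus at most $3/4$, non-negative real part and non-positive imaginary part. By Taylor's formula,
\[
  I=1+b-\mathrm{i}b+I',\qquad b=b(x)=\frac{15}{8\sqrt2\,x},
\]
where $\operatorname{Re}I'\geq0$, $\operatorname{Im}I'\leq0$ and $|I'|\leq105/(128x^2)\leq b^2/2$. Therefore
\begin{equation}\label{eq:I}
  0\leq-\arg I\leq\frac{b+b^2/2}{1+b}\leq b,\qquad|I|\leq\sqrt{(1+b)^2+b^2}+\frac{b^2}{2}.
\end{equation}

\subsection*{Step 4: conclusion}
For $x\geq5/3$ we have $\Theta\geq x/\sqrt2+\pi/8\geq\pi/2$. The function $x\mapsto x/\sqrt2+\pi/8+b(x)$ is an upper bound for $\Theta$. It is increasing on $[5/3,\infty)$ with slope at most $1/\sqrt2$, and at $x_0=5.78$ it is less than $4.71<3\pi/2$. Hence $\cos\Theta\leq0$ on $[5/3,x_0]$, and
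\[
  \cos\Theta\leq\frac t{\sqrt2}\qquad\text{for }x=x_0+t,\ t\geq0.
\]
For $x\geq x_0$ we also have $b\leq0.23$, so that $|I|\leq1.28$ by \eqref{eq:I}. Since $64\pi^{3/2}\times1.28<457$, formula \eqref{eq:phase} gives
\[
  A\leq457\,\sup_{t>0}\ t\,(x_0+t)^{-9/2}\e^{-(x_0+t)/\sqrt2}.
\]
The derivative of the function in the supremum has the sign of $1-\frac{9t}{2(x_0+t)}-\frac t{\sqrt2}$. This expression is decreasing, positive at $t=0.7$ and negative at $t=0.75$. The supremum is thus attained in $[0.7,0.75]$, and
\[
  A\leq457\times0.75\times6.48^{-9/2}\,\e^{-6.48/\sqrt2}\leq457\times0.75\times2.29\cdot10^{-6}<8\cdot10^{-4}.
\]
This proves the lemma.\qed

\section{Proofs of Corollaries~\ref{co:static} and~\ref{co:mixing}}
\label{sec:proofcor}

We return to the variables of \eqref{eq:Pn}, and take $n$ so large that $\theta_n\geq1$. Under Assumption~\ref{as:phi}, all the constants below are uniform over the potentials $V_\alpha$ with $0\leq\alpha\leq\alpha_0$.

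\begin{lemma}[A priori bounds]\label{le:apriori}
Under Assumption~\ref{as:V}, there are constants $C$, $C_1$ and $R_0\geq2$ such that:
\begin{enumerate}
\item whatever the positions of the other particles, $\rho_i\leq Cn$ everywhere, and $\rho_i(y)\leq C\e^{-\theta_n|y|}$ for $|y|\geq R_0$;
\item the initial law of Algorithm~\ref{algo:metro} has a symmetric density with respect to $P_n$, bounded by $\e^{C\beta_n}$;
\item the event $\Omega=\{n^{-2}\sum_{i\neq j}g(x_i-x_j)\leq C_1\}$ satisfies $P_n(\Omega^c)\leq\e^{-\beta_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound $\rho_i\leq Cn$ is \eqref{eq:sup} with $n-1$ frozen particles and $\kappa=\theta_n\Lambda/d$. Next, $\rho_i$ is proportional to $\e^{-\theta_nW}$, where $W=V+\frac2n\sum_{j\neq i}g(\cdot-x_j)\geq V$. The average of $W$ over $B_1$ is bounded above by a constant $C_0$, uniformly in the $x_j$. By Jensen's inequality, $\int\e^{-\theta_nW}\geq|B_1|\e^{-\theta_nC_0}$. Hence $\rho_i\leq|B_1|^{-1}\e^{-\theta_n(V-C_0)}$, and (1) follows from the growth of $V$.

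The initial law is uniform on a symmetric set of volume $n!\,(2\ell)^{-dn}\geq C^{-n}$. On this set, points in the cubes indexed by $u\neq u'$ are at distance at least $c|u-u'|/\ell$, so that $H_n\leq C$. Moreover $(\int\e^{-\theta_nV})^n\leq\e^{C\beta_n}$ and $g\geq0$. Therefore $\e^{-C\beta_n}\leq Z_n\leq\e^{C\beta_n}$, which gives (2). Finally,
\[
  P_n(\Omega^c)\leq Z_n^{-1}\e^{-C_1\beta_n}\Big(\int\e^{-\theta_nV}\Big)^n,
\]
which gives (3) for $C_1$ large enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:static}]
For $F=\sum_if(x_i)$ we have $\dE\Var_i(F)\leq\Var(f(x_i))$. Applying \eqref{eq:gap} to the real and imaginary parts of $F$ gives \eqref{eq:structure}.

For the energy, note that $\Var_i(\beta_nH_n)=\Var_i(\log\rho_i(x_i))\leq\int\rho_i\log^2\rho_i$. We have $t\log^2t\leq t^2$ for $t\geq1$, and $t\log^2t\leq3\sqrt t$ for $t\leq1$. By Lemma~\ref{le:apriori}(1), it follows that
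\[
  \Var_i(\beta_nH_n)\leq C+\int\rho_i^2.
\]
In view of \eqref{eq:gap}, it is enough to bound $\dE\int\rho_1^2=\dE[\rho_1(x_1)]$ by a constant.

We pass to the units \eqref{eq:normal}, by a dilation of order $n^{1/d}$, and use the notation of Appendix~\ref{sec:proofgap} for the pair $(i,j)=(1,2)$. By \eqref{eq:sup}, there is $r_0>0$, depending only on $d$, such that every ball of radius $r_0$ carries at most half of $\int w$. Hence
\[
  N(x_2)\geq\frac12\e^{-\tau g(r_0)}\int w\geq cN(x_1).
\]
By Lemma~\ref{le:rank},
\[
  \rho_1(x_1)\leq\frac{w(x_1)}{N(x_2)}\leq CD_{12}\leq C\,\sE_2\omega_{12}.
\]
By \eqref{eq:sumomega} and exchangeability, $\dE\,\omega_{12}\leq1/(n-1)$. Undoing the dilation multiplies densities by a factor of order $n$, which gives the required bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:mixing}]
The operator $\sG$ is non-negative. By Theorem~\ref{th:gap}, its norm on centered symmetric functions is at most $1-3/(4n)$.

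Lemma~\ref{le:apriori}(1) gives $\gamma\rho_i\leq m$ with $\gamma=1/(Cn)$. The Metropolis update of particle $i$ moves it from $x_i$ to $y$ with density
\[
  \min\Big(m(y),\ \rho_i(y)\frac{m(x_i)}{\rho_i(x_i)}\Big)\geq\gamma\rho_i(y).
\]
The Markov operator of Algorithm~\ref{algo:metro} is thus $\sM=\gamma\sG+(1-\gamma)\mathsf{R}$, where $\mathsf{R}$ is a Markov operator preserving $P_n$, hence a contraction of $L^2(P_n)$. The operator $\sM$ is self-adjoint and preserves symmetric functions. So, for every symmetric probability density $f\in L^2(P_n)$, the density after $T$ steps is $\sM^Tf$, and
\begin{equation}\label{eq:contraction}
  \|\sM^Tf-1\|\leq\e^{-cT/n^2}\|f-1\|.
\end{equation}
The same holds for $\sG$, with $n$ in place of $n^2$. We conclude with Lemma~\ref{le:apriori}(2), since the $L^2$ distance between densities bounds the total variation distance.
\end{proof}

\section{Proof of Theorem~\ref{th:cond}}
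\label{sec:proofcond}

We use two known results, for a fixed $p\in(1,q)$. First, under the growth condition of Assumption~\ref{as:V}, $\mu_n$ satisfies a large deviation principle at speed $\beta_n$ in the $p$-Wasserstein topology, with good rate function $I=\cE-\min\cE$. This is proved in \cite{DLR}, see also \cite[Section~3.1]{CFS}, and it applies to each $V_\alpha$. Second, by \cite[Theorem~3.7]{CFS}, the infimum $I_*$ of $I$ over the closed set $\{\nu:\nu(\varphi)\leq0\}$ is attained only at $\mu^\varphi$, and equals the infimum over the interior of this set. In particular,
\begin{equation}\label{eq:lower}
  P_n(S\leq0)\geq\e^{-\beta_n(I_*+o(1))}.
\end{equation}

The function $\mathsf{p}(\alpha)=P_n^\alpha(S\leq0)$ is continuous. By the large deviation principle and Assumption~\ref{as:phi}, $\mathsf{p}(0)\to0$ and $\mathsf{p}(\alpha_0)\to1$ as $n\to\infty$. So $\mathcal{A}_n$ is not empty for large $n$. In Steps 1 to 4 we fix $\alpha\in\mathcal{A}_n$, and $\dE$ and $\|\cdot\|$ refer to $P_n^\alpha$.

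\subsection*{Step 1: mass near the threshold}
We apply \eqref{eq:gap} to $F=\ind_{S\leq0}$, whose variance is at least $3/16$. The quantity $\dE\Var_i(F)$ is half the probability that $F$ changes when $x_i$ is redrawn. Let $M$ be the oscillation of $\varphi$ on $B_{R_0}$. If the old and new positions both lie in $B_{R_0}$, then $F$ can change only if $|S|\leq M$. By Lemma~\ref{le:apriori}(1),
\[
  \frac3{16}\leq\frac{2n}{3}\Big(P_n^\alpha(|S|\leq M)+C\e^{-\theta_n}\Big).
\]
Hence, for large $n$,
\begin{equation}\label{eq:window}
  P_n^\alpha(|S|\leq M)\geq\frac cn.
\end{equation}

\subsection*{Step 2: a flow across the threshold}
By Assumption~\ref{as:phi}, there is a smooth compactly supported vector field $\psi$ such that $u=\psi\cdot\nabla\varphi$ satisfies $\mu^\varphi(u)=2c_0>0$. Since $I$ is a good rate function and $\mu^\varphi$ is the unique constrained minimizer, there is $\delta>0$ such that the infimum of $I$ over the closed set $\{\nu:\nu(\varphi)\leq\delta,\ \nu(u)\leq c_0\}$ is strictly larger than $I_*$. On $\{|S|\leq M\}$, the density of $P_n^\alpha$ with respect to $P_n$ is at most $\e^{\theta_n\alpha_0M}/P_n(S\leq0)$. As $\theta_n=o(\beta_n)$, the large deviation upper bound and \eqref{eq:lower} give
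\begin{equation}\label{eq:speed}
  P_n^\alpha\big(|S|\leq M,\ \mu_n(u)\leq c_0\big)\leq\e^{-c\beta_n}.
\end{equation}

For small $|t|$, let $\mathcal{T}_t$ be the diffeomorphism of $(\dR^d)^n$ that sends each $x_i$ to $x_i+t\psi(x_i)$. Let $H_n^\alpha$ be the Hamiltonian of $P_n^\alpha$, and set
\[
  \Psi_t(x)=\beta_nH_n^\alpha(\mathcal{T}_tx)-\log\det\nabla\mathcal{T}_t(x).
\]
By a change of variables, every Borel set $B$ satisfies
\begin{equation}\label{eq:change}
  P_n^\alpha(\mathcal{T}_tB)=\dE\big[\ind_B\,\e^{\Psi_0-\Psi_t}\big].
\end{equation}
Since $\psi$ is Lipschitz, the second derivative in $t$ of $g\big(x-y+t(\psi(x)-\psi(y))\big)$ is bounded by $Cg(x-y)$. The potential and Jacobian terms contribute at most $C\beta_n$ to $|\partial_t^2\Psi_t|$. Writing $\Psi'=\partial_t\Psi_t|_{t=0}$, we get
\begin{equation}\label{eq:taylor}
  |\Psi_t-\Psi_0-t\Psi'|\leq C\beta_nt^2\qquad\text{on }\Omega.
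\end{equation}
Taking $B=\Omega$ and $t=\pm\beta_n^{-1/2}$ in \eqref{eq:change} yields $\dE[\ind_\Omega\exp(|\Psi'|/\sqrt{\beta_n})]\leq C$. We combine this bound, by Markov's inequality, with \eqref{eq:window}, \eqref{eq:speed} and Lemma~\ref{le:apriori}(3). For large $n$, the event
\[
  \mathcal{G}=\Omega\cap\big\{|S|\leq M,\ \mu_n(u)>c_0,\ |\Psi'|\leq2\sqrt{\beta_n}\log n\big\}
\]
then satisfies $P_n^\alpha(\mathcal{G})\geq c/n$.

\subsection*{Step 3: proof of (1)}
Set $t_n=2(M+1)/(c_0n)$, and let $x\in\mathcal{G}$ and $|t|\leq t_n$. Since $d\geq3$, \eqref{eq:taylor} gives
\[
  |\Psi_t-\Psi_0|\leq Cn^{1/d-1/2}\log n\leq1
\]
for large $n$. Moreover $\partial_tS(\mathcal{T}_tx)=n(\mu_n(u)+O(t_n))$ lies in $[c_0n/2,Cn]$. As $t$ runs over $[-t_n,t_n]$, the value $S(\mathcal{T}_tx)$ therefore crosses the whole interval $\mathcal{W}=[-1/\theta_n,0]$. It stays in $\mathcal{W}$ for a fraction at least $c/\theta_n$ of the time. By Fubini's theorem, there is $t\in[-t_n,t_n]$ such that
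\[
  B=\{x\in\mathcal{G}:S(\mathcal{T}_tx)\in\mathcal{W}\}
\]
has probability at least $c/(n\theta_n)$. By \eqref{eq:change},
\[
  P_n^\alpha(S\in\mathcal{W})\geq P_n^\alpha(\mathcal{T}_tB)\geq\frac{c}{n\theta_n}.
\]
The acceptance probability $r$ of Algorithm~\ref{algo:reject} is at least $\e^{-\alpha_0}$ on $\{S\in\mathcal{W}\}$. Hence $\bar r=\dE\,r\geq c/\beta_n$. Since $\bar r$ is the ratio in \eqref{eq:chernoff}, this proves (1).

\subsection*{Step 4: proof of (2)}
The law of $X_n$ given $S\leq0$ has density $r/\bar r$ with respect to $P_n^\alpha$. Put $\eta=\varepsilon\bar r/4\leq1/8$. We claim that at each trial, conditionally on all earlier rejections, the configuration has a symmetric density $f$ with $\|f-1\|\leq\eta$.

For the first trial, this follows from \eqref{eq:contraction}, Lemma~\ref{le:apriori}(2) and the choice of $T_0$. Suppose that it holds at some trial. Since $\bar r\leq\mathsf{p}(\alpha)\leq3/4$, we have $\dE[(1-r)f]\geq1/4-\eta\geq1/8$. The density after a rejection is $(1-r)f/\dE[(1-r)f]$, which is symmetric and has norm at most $9$. The claim for the next trial follows from \eqref{eq:contraction} and the choice of $T_1$.

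Each trial thus succeeds with conditional probability $\dE[rf]\geq\bar r/2$. The expected number of steps is at most $T_0+2T_1/\bar r$, which has the stated order. Given that the algorithm stops at a given trial, its output has density $rf/\dE[rf]$. The total variation distance between this law and the target is at most $\dE[r|f-1|]/\bar r\leq\eta/\bar r\leq\varepsilon$. Averaging over the stopping time proves (2).

\subsection*{Step 5: proof of (3)}
By \eqref{eq:gap} and Lemma~\ref{le:apriori}(1), the variance of $S$ under $P_n^\alpha$ is at most $Cn$ for all $\alpha\in[0,\alpha_0]$. The derivative $\mathsf{p}'(\alpha)$ is $-\theta_n$ times the covariance of $S$ and $\ind_{S\leq0}$, so that $|\mathsf{p}'|\leq C\theta_n\sqrt n$.

We proceed by bisection on $[0,\alpha_0]$. At the midpoint of the current interval, we estimate $\mathsf{p}$ from $O(\log(n/\varepsilon))$ independent runs of Algorithm~\ref{algo:metro}, each accurate to $1/32$ in total variation. By Hoeffding's inequality, the error is at most $1/16$ with probability at least $1-\varepsilon/n$. We stop if the estimate lies in $[3/8,5/8]$. Otherwise we keep the right half of the interval if the estimate is below $3/8$, and the left half if it is above $5/8$.

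As long as the estimates are accurate, the current interval contains a point where $\mathsf{p}=1/2$, and the point at which we stop belongs to $\mathcal{A}_n$. By the bound on $\mathsf{p}'$, after $O(\log n)$ rounds the midpoint satisfies $|\mathsf{p}-1/2|\leq1/16$, which forces the procedure to stop. For large $n$, the probability that one of these estimates is inaccurate is at most $\varepsilon$.\qed

\end{document}
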